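# Finite-time boundary measurements determine the memory of a viscoelastic body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a three-dimensional isotropic viscoelastic body whose memory kernels depend on position and are merely integrable in time. We prove that the displacement-to-traction map on a time interval $(0,T)$, $T>T_0$, determines the density, both instantaneous Lamé moduli, and both memory kernels on $(0,T-T_0)$. The delay $T_0$ is independent of the kernels and of $T$. No assumption is made on the geometry of the rays. For materials of Kelvin–Voigt or fractional Kelvin–Voigt type we obtain $T_0=0$, which is optimal. The same results hold for the scalar viscoelastic wave equation in dimensions $n\ge3$.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^n$ be a bounded smooth domain. A *modulus* $\gamma$ consists of a real *instantaneous value* $\gamma^\circ\in C^\infty(\overline\Omega)$ and a real measurable *kernel* $k_\gamma(t,x)$ such that, for some $\omega_0$,
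$$\int_0^\infty e^{-\omega_0t}\|k_\gamma(t,\cdot)\|_{C^l(\overline\Omega)}\,dt<\infty\qquad\text{for all }l.$$
Its action on functions vanishing for $t<0$, and its symbol, are
$$\gamma f(t)=\gamma^\circ f(t)-\int_0^tk_\gamma(s)f(t-s)\,ds,\qquad \gamma(z,x)=\gamma^\circ(x)-\int_0^\infty e^{-zt}k_\gamma(t,x)\,dt .$$
No regularity in $t$ is required. In particular, singularities $t^{p(x)-1}$ of smooth, unknown, variable order $p(x)>0$ are allowed.

Fix $\alpha\in[0,1]$. We study
$$\rho\,\partial_t^2u=\operatorname{div}\partial_t^\alpha\sigma(u)\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=f,\qquad u=0\ \text{ for }t<0,\tag{1.1}$$
in two cases.

* **(E)** $n=3$ and $\sigma(u)=\lambda(\operatorname{div}u)I+2\mu\,\varepsilon(u)$, where $\varepsilon(u)$ is the symmetric gradient. The density $\rho(x)$ is smooth, $\lambda$ and $\mu$ are moduli, and $\rho$, $\mu^\circ$, $3\lambda^\circ+2\mu^\circ$ are positive on $\overline\Omega$.
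* **(S)** $n\ge3$, $u$ is scalar, $\rho=1$, and $\sigma(u)=\gamma\nabla u$ with $\gamma^\circ>0$ on $\overline\Omega$.

The main case is $\alpha=0$, Boltzmann's law. There we ensure well-posedness by assuming
$$\operatorname{Re}\big(\bar z\,\gamma(z,x)\big)\ge c>0\quad\text{for large }\operatorname{Re}z,\tag{1.2}$$
in case (E) for $\gamma=\mu$ and $\gamma=3\lambda+2\mu$.

Condition (1.2) holds under the usual physical hypotheses: $k_\gamma\ge0$ is nonincreasing in $t$, and $\gamma^\circ-\int k_\gamma\,dt$ has a positive lower bound. Indeed, $\operatorname{Re}\gamma$ then has the same lower bound and $\operatorname{Im}z\operatorname{Im}\gamma\ge0$. It also holds for every kernel that is smooth and compactly supported in $[0,\infty)$, since then $\gamma-\gamma^\circ=O(1/|z|)$.

For $\alpha>0$ no such condition is needed. The kernel $-G(x)t^{\alpha-1}/\Gamma(\alpha)$ then gives the (fractional) Kelvin–Voigt law $\gamma^\circ\partial_t^\alpha+G$.

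The data are the map $\mathcal R^T$ that sends $f\in C_c^\infty((0,\infty)\times\partial\Omega)$ to the normal component of $\partial_t^\alpha\sigma(u)$ on $(0,T)\times\partial\Omega$.

### 1.2 Previous results

With data for all $t>0$, the Laplace transform gives a Calderón problem at each frequency; see [BDU, J]. Dyatlov [Dy] obtained finite-time uniqueness for the constant-speed wave equation with a memory term of order zero in space.

For a general kernel in the *principal part*, the finite-time results known to me recover its Taylor series at $t=0$.

* Romanov [R] treats smooth kernels when the wave speeds are simple.
* Covi, de Hoop and Salo [CHS] treat the scalar equation with smooth kernel. For $n\ge3$ they assume a convex foliation.
* Grebnev and Stefanov [GS], the starting point of this paper, treat the scalar equation with singular kernel $t^{p-1}m(t,x)$ and constant equilibrium stiffness. They recover the integral of the kernel and the Taylor series of $m$ at $t=0$, in a scaling where the kernel carries a factor $h^{1-p}$ at wavelength $h$. As they observe, a perturbation of $m$ that is flat at $t=0$ is invisible to their high-frequency expansion.

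Without memory, the static problem for (E) was solved in 2026 by OpenAI [O] and by Diao and Durdiev [DD]. Diao, Dong, Durdiev and Zhou [DDDZ] then proved finite-time uniqueness for $T$ larger than twice the shear filling time. They continue the data to all times, which is impossible with memory, because later data depend on later values of the kernel. For the scalar Kelvin–Voigt equation with time-dependent viscosity, under a simplicity assumption, see [QFYZ].

### 1.3 The result

**Theorem 1.** *Consider two media, both of type (E) or both of type (S), with the same $\alpha$ and with $\mathcal R_1^T=\mathcal R_2^T$.*

**(a)** *Let $\alpha=0$. There is $T_0<\infty$ such that, if $T>T_0$, the densities and instantaneous moduli coincide in $\Omega$, and the kernels coincide almost everywhere in $(0,T-T_0)\times\Omega$. The number $T_0$ depends only on $\Omega$, on the $C^{n+4}$ norms of the densities and instantaneous moduli, and on the lower bounds in their positivity conditions.*

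**(b)** *If $0<\alpha\le1$, the same holds with $T_0=0$.*

Conversely, the density, the instantaneous moduli and the kernels on $(0,T)$ determine $\mathcal R^T$ (see §2). So (b) describes exactly the information in the data.

In (a) some delay is necessary. In (S), compare $\gamma=1$ with a medium having $\gamma^\circ=1$ and a smooth kernel compactly supported in $\{t>t_0,\ \operatorname{dist}(x,\partial\Omega)>d_0\}$. By finite speed of propagation, the data agree until time $t_0+2d_0$.

If the kernels are real-analytic in $t>0$, as all completely monotone kernels are, then any $T>T_0$ determines the entire constitutive law.

I do not obtain the optimal $T_0$ in (a); without memory, [DDDZ] gives a sharper time. Dimension two and partial data are not treated.

### 1.4 Method

Finite-time data determine the stationary boundary map $\Lambda(z)$ only up to $O(e^{-T\operatorname{Re}z})$, as in Simon's one-dimensional local Borg–Marchenko theorem [Si]. Complex geometrical optics (CGO) solutions with parameter $\tau$ amplify this error by $e^{C\tau}$. This appears to force $\tau=O(|z|)$, which is far too small to detect exponentially small differences of symbols.

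The main new ingredient, Theorem 2, replaces $e^{C\tau}$ by $\tau^Ne^{T_0z}$. We may then take $\tau$ exponentially large in $z$. Its proof shows that the logarithm of the relevant operator norm is almost subharmonic in $z$. This is a curvature computation in the spirit of Berndtsson [Be], combined with convexified Carleman weights as in [KSU].

The fixed-frequency arguments are quantitative versions of known ones. Section 4 follows [NU, DDDZ], and §6 follows [SU]. Section 7 uses a four-component reduction as in [ER], Eskin's holomorphic dependence on the null direction [E], and the rank-three structure of [O, DD, DDDZ]. We prove the versions we need.

## 2. The Laplace transform

Put $\nu=2-\alpha$ and $\Pi=\{\operatorname{Re}z>\omega\}$, where $\omega\ge1$ is large and will be increased finitely many times. Dot products and transposes are bilinear. By dominated convergence, $\gamma(z)\to\gamma^\circ$ in $C^\infty$ as $\operatorname{Re}z\to\infty$, uniformly in $\operatorname{Im}z$.

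From now on moduli denote their symbols. Equation (1.1) becomes
$$L(z)u:=\operatorname{div}\sigma(u)-z^\nu\rho u=0 .$$

On $\Pi$ we have $\operatorname{Re}(\bar zz^\alpha\gamma)\ge c>0$ for the moduli named in (1.2). For $\alpha=0$ this is (1.2). For $\alpha>0$ it follows from $|\arg(\bar zz^\alpha)|\le(1-\alpha)\pi/2$. Hence $-\bar zz^\alpha L(z)$ is coercive on $H^1_0$; in case (E), split $\varepsilon(u)$ into trace and trace-free parts and use Korn's inequality.

The Dirichlet solution operator and the Dirichlet-to-Neumann map $\Lambda(z):H^{1/2}\to H^{-1/2}$ are therefore holomorphic and polynomially bounded on $\Pi$. Laplace inversion gives the unique exponentially bounded solution of (1.1). Its traction has transform $z^\alpha\Lambda(z)\hat f(z)$.

For large $N$, the function $z^{\alpha-N}(\Lambda_1-\Lambda_2)$ is the Laplace transform of a continuous, exponentially bounded operator function $a(t)$ vanishing for $t\le0$. The difference of the tractions is $\partial_t^N(a*f)$. Thus $\mathcal R_1^T=\mathcal R_2^T$ if and only if $a=0$ on $(0,T)$. By the Paley–Wiener theorem, this is equivalent to a bound
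$$\|\Lambda_1(z)-\Lambda_2(z)\|\le C|z|^Ne^{-T\operatorname{Re}z},\qquad z\in\Pi.\tag{2.1}$$

A dot over a coefficient denotes a difference, as in $\dot\rho=\rho_1-\rho_2$. If $L_ju_j=0$ in $\Omega$, Green's formula gives
$$\langle(\Lambda_1-\Lambda_2)u_1,u_2\rangle=H_z(u_1,u_2):=\int_\Omega\dot\sigma(u_1):\nabla u_2+z^\nu\dot\rho\,u_1\cdot u_2 .\tag{2.2}$$
If the two laws agree up to time $T$, their symbols differ by $O(e^{-T\operatorname{Re}z})$, and (2.2) yields (2.1). This is the converse stated after Theorem 1.

**Notation for real $z\to+\infty$.** We write $A\lesssim A'$ if, for every $\epsilon>0$, we have $A\le C_\epsilon e^{\epsilon z}A'$ for large $z$. We write $\mathcal O(A')$ for a quantity of size $\lesssim A'$.

A family $f(z)$ of smooth functions on a compact smooth domain or manifold belongs to $\mathcal I_a$ if $\|f\|_{C^l}\lesssim e^{-az}$ for all $l$. Members of $\mathcal I_0$ are called *tame*. Each $\mathcal I_a$ is stable under differentiation and under multiplication by tame families. Also $\mathcal I_a=\bigcap_{a'<a}\mathcal I_{a'}$.

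**Lemma 1.**

1. *If $f$ is tame and $\|f\|_{H^{-l}}\lesssim e^{-az}$ for one $l\ge0$, then $f\in\mathcal I_a$.*
2. *Let $e^{-\omega_0t}k\in L^1(0,\infty)$ and $a>0$. If $|c-\int_0^\infty e^{-zt}k\,dt|\lesssim e^{-az}$, then $c=0$ and $k=0$ a.e. on $(0,a)$.*

*Proof.* For (1), interpolate between $H^{-l}$ and Sobolev spaces of arbitrarily high order.

For (2), letting $z\to\infty$ gives $c=0$. For $a'<a$, the function $\int_0^{a'}e^{z(a'-t)}k(t)\,dt$ is entire of exponential type. It is bounded on $\operatorname{Re}z\le0$ and on the positive axis. By Phragmén–Lindelöf it is constant, and it tends to $0$ as $z\to-\infty$. ∎

## 3. A finite-time principle

Let $B=\{|x|<r\}\supset\overline\Omega$. Unlabelled norms of functions are in $L^2(B)$. A family of operators on $\mathbb C^d$-valued functions is *admissible* if
$$P(z)=\Delta+\sum_{l=1}^nA_l\partial_l+A_0+z^\nu V,\qquad V=\begin{pmatrix}v'I&*\\0&v''I\end{pmatrix}.$$
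Here $v'$ and $v''$ are scalar, and one block may be absent. The matrices $A_l$ and $V$ are smooth in $x\in\overline B$. As $H^{n+1}(B)$-valued functions of $z\in\Pi$, they are holomorphic and bounded by a constant $K$.

Suppose $P(z)W=0$ in $B$, $|z|^\nu\le\tau^2$, $\eta$ is a real unit vector, and $B'\Subset B$. Summing the interior elliptic estimate over balls of radius comparable to $1/\tau$ gives
$$\sum_{l\le2}\tau^{-l}\|e^{-\tau\eta\cdot x}\nabla^lW\|_{L^2(B')}\le C\|e^{-\tau\eta\cdot x}W\|.\tag{3.1}$$

**Theorem 2.** *Let $P_1,P_2$ be admissible. Let $\mathcal B_z(W_1,W_2)$ be the integral over $\Omega$ of a bilinear expression in the derivatives of order $\le2$ of $W_1$ and $W_2$. Assume its coefficients are holomorphic and polynomially bounded on $\Pi$, with values in $L^\infty(\Omega)$. Suppose that, for $z\in\Pi$ and all solutions $W_j\in L^2(B)$ of $P_j(z)W_j=0$,*
$$|\mathcal B_z(W_1,W_2)|\le C|z|^{C}e^{-T\operatorname{Re}z}\|W_1\|_{H^2(\Omega)}\|W_2\|_{H^2(\Omega)}.\tag{3.2}$$
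*Then there are $N$ and $T_0$ such that, for real $z\to+\infty$,*
$$|\mathcal B_z(W_1,W_2)|\lesssim\tau^Ne^{-(T-T_0)z}\,\|e^{-\tau\eta\cdot x}W_1\|\,\|e^{\tau\eta\cdot x}W_2\|,\tag{3.3}$$
*uniformly in $\tau\ge z^2$, in the unit vector $\eta$, and in the solutions. If $\nu=2$, then $T_0$ depends only on $(n,d,r,K)$. If $1\le\nu<2$, then $T_0=0$.*

Call a constant *structural* if it depends only on $(n,d,r,K)$.

### 3.1 A right inverse

Give $H_0^2(B)$ the norm $\|v\|_{2,\tau}^2=\sum_{l\le2}\tau^{-2l}\|\nabla^lv\|^2$, and let $H_\tau^{-2}$ be its dual.

**Lemma 2.** *There are structural constants $\kappa_0$, $C$ and $\epsilon_0\in(0,1]$ with the following property. Let $1\le b\le\epsilon_0\tau$ and $|z|^\nu\le b\tau$. Put*
$$\phi=\tau\,\eta\cdot x+\tfrac12\kappa_0b\,(\eta\cdot x)^2,\qquad\Sigma=\operatorname{diag}(I,b^{-1/2}I),\qquad\mathbf P(z)=e^{-\phi}\Sigma^{-1}P(z)\Sigma e^{\phi}.$$
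*Then $\mathbf P(z):L^2(B)\to H_\tau^{-2}$ is onto. Its right inverse $G(z)$ with range $(\ker\mathbf P(z))^\perp$ satisfies $\|G(z)\|\le C/(\tau\sqrt b)$.*

*Proof.* By duality it suffices to prove
$$\tau\sqrt b\,\|v\|_{2,\tau}\le C\|\mathbf P(z)^tv\|,\qquad v\in C_c^\infty(B).$$
Take $\eta\cdot x=x_1$ and write $\kappa=\kappa_0b$.

First consider the scalar operator $\Delta+q$, with $q=z^\nu v'$ or $q=z^\nu v''$. Then $|q|+|\nabla q|\le\Theta:=Cb\tau$. We take $\kappa_0$ large and afterwards $\epsilon_0$ small, so that
$$\kappa\tau\ge24\Theta,\qquad \tau/2\le\phi'\le2\tau\ \text{ on }B,\qquad\Theta\le\tau^2,\qquad\kappa\le\tau^2 .$$
Split $e^\phi(\Delta+q)e^{-\phi}$ into its symmetric and antisymmetric parts,
$$\mathsf S=\Delta+\phi'^2+\operatorname{Re}q,\qquad\mathsf A=-2\phi'\partial_1-\kappa+i\operatorname{Im}q .$$
Integration by parts gives
$$\begin{aligned}2\operatorname{Re}(\mathsf Sv,\mathsf Av)&=4\kappa\|\partial_1v\|^2+4\kappa\|\phi'v\|^2+2\!\int\!\phi'\,\partial_1(\operatorname{Re}q)|v|^2+2\operatorname{Re}(\Delta v,i(\operatorname{Im}q)v)\\&\ge(\kappa\tau^2-4\Theta\tau)\|v\|^2-2\Theta\|\nabla v\|\|v\| .\end{aligned}$$
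From $\|\nabla v\|^2\le\|\mathsf Sv\|\|v\|+5\tau^2\|v\|^2$ we get $\|\nabla v\|\le\tau^{-1}\|\mathsf Sv\|+3\tau\|v\|$. Hence
$$2\Theta\|\nabla v\|\|v\|\le\tfrac12\|\mathsf Sv\|^2+8\Theta\tau\|v\|^2,$$
and so
$$\|(\mathsf S+\mathsf A)v\|^2\ge\tfrac12\|\mathsf Sv\|^2+\tfrac12\kappa\tau^2\|v\|^2 .$$
Since $\|\nabla^2v\|=\|\Delta v\|\le\|\mathsf Sv\|+5\tau^2\|v\|$, we obtain
$$\tau\sqrt\kappa\,\|v\|_{2,\tau}\le C\|(\mathsf S+\mathsf A)v\|$$
with an absolute constant $C$.

The operator $\mathbf P(z)^t$ is a diagonal matrix of such scalar operators plus a remainder. Conjugation by $\Sigma$ multiplies upper right blocks by $b^{-1/2}$ and lower left blocks by $b^{1/2}$. So the off-diagonal block of $z^\nu V$ becomes $O(\tau\sqrt b)$, and each $A_l$ becomes $O(\sqrt b)$ in $W^{1,\infty}$. The remainder is therefore at most $C\tau\sqrt b\,\|v\|_{2,\tau}$, with $C$ independent of $\kappa_0$. It is absorbed when $\kappa_0$ is large. ∎

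### 3.2 Almost subharmonicity

Fix $\tau$ and $\eta$. Let $M(z)\in[-\infty,\infty)$ be the logarithm of the best constant in
$$|\mathcal B_z(W_1,W_2)|\le e^{M(z)}\|e^{-\tau\eta\cdot x}W_1\|\,\|e^{\tau\eta\cdot x}W_2\|,\qquad P_j(z)W_j=0 .$$
We allow subharmonic functions to be identically $-\infty$.

**Lemma 3.** *Let $1\le b\le\epsilon_0\tau$. On $\Pi\cap\{|z|^\nu<b\tau\}$ there is a subharmonic function $U$ with $M\le U\le M+C_1b$, where $C_1$ is structural.*

*Proof.* Apply Lemma 2 to $(P_1,\eta)$ and to $(P_2,-\eta)$, obtaining $\phi_j$, $\mathbf P_j$ and $G_j$. Through $W_j=\Sigma e^{\phi_j}w_j$, regard $\mathcal B_z$ as a form on $\ker\mathbf P_1(z)\times\ker\mathbf P_2(z)$. Let $\widetilde M(z)$ be the logarithm of its norm there. Comparing the weights gives $|\widetilde M-M|\le Cb$.

Let primes denote $z$-derivatives. Estimating the transpose as in Lemma 2,
$$\|\mathbf P_j'(z)\|\le C\tau\sqrt b\sum_l\|A_l'\|_{H^{n+1}}+C\|(z^\nu V)'\|_{H^{n+1}} .$$
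Form, from the coefficients of $P_j$, the holomorphic Hilbert-space-valued function
$$h_j=C\Big(A_0,\dots,A_n,\frac{z^\nu V}{\tau\sqrt b}\Big).$$
For a suitable structural $C$ it satisfies
$$\|G_j(z)\mathbf P_j'(z)\|\le\|h_j'(z)\|,\qquad\|h_j(z)\|^2\le C'b .\tag{3.4}$$
It now suffices to show that $U_0=\widetilde M+\|h_1\|^2+\|h_2\|^2$ is subharmonic.

Fix $z_0$. For $z$ near $z_0$ put
$$\Gamma_j(z)=\big[I+G_j(z_0)(\mathbf P_j(z)-\mathbf P_j(z_0))\big]^{-1}.$$
Then $\mathbf P_j(z)\Gamma_j(z)=\mathbf P_j(z_0)$, so $\Gamma_j(z)$ maps $\ker\mathbf P_j(z_0)$ onto $\ker\mathbf P_j(z)$. The range of $\Gamma_j(z)-I$ lies in the range of $G_j(z_0)$, which is orthogonal to $\ker\mathbf P_j(z_0)$. By Pythagoras and (3.4), for $|z-z_0|=s$,
$$\big\|\Gamma_j(z)|_{\ker\mathbf P_j(z_0)}\big\|^2\le1+s^2\|h_j'(z_0)\|^2+O(s^3).$$

By (3.1), a family of solutions that is holomorphic in $L^2(B)$ is also holomorphic in $H^2(\Omega)$. Hence $\widehat{\mathcal B}_z=\mathcal B_z(\Gamma_1(z)\cdot,\Gamma_2(z)\cdot)$ is a holomorphic family of bounded forms on fixed spaces, and $\log\|\widehat{\mathcal B}_z\|$ is subharmonic. It follows that $e^{\widetilde M}$ is continuous at $z_0$, that $\widetilde M(z_0)=\log\|\widehat{\mathcal B}_{z_0}\|$, and that
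$$\widetilde M(z)\ge\log\|\widehat{\mathcal B}_z\|-\tfrac12s^2\sum_j\|h_j'(z_0)\|^2-O(s^3).$$

The mean of $\|h_j\|^2$ over $|z-z_0|=s$ is at least $\|h_j(z_0)\|^2+s^2\|h_j'(z_0)\|^2$. So the mean of $U_0$ is at least $U_0(z_0)-O(s^3)$. For every $\epsilon>0$, the function $U_0+\epsilon|z|^2$ therefore has the local sub-mean-value property. Letting $\epsilon\downarrow0$ finishes the proof. ∎

### 3.3 Proof of Theorem 2

Let $z_*$ be real and large, and let $\tau\ge z_*^2$. Define $R_0$ by $(2R_0)^\nu=\epsilon_0\tau^2$, and put
$$R_i=2^{-i}R_0,\qquad\Pi_i=\Pi\cap\{|z-\omega|<R_i\},\qquad\xi=\operatorname{Re}z-\omega .$$
Choose $I\ge0$ with $z_*\le R_I<2z_*$. Then $z_*\in\Pi_I$ and $I=O(\log\tau)$. For $i\le I$ we have $|z|<2R_i$ on $\Pi_i$, so Lemma 3 applies there with $b_i=\max(1,\epsilon_0\tau2^{-i\nu})$.

On $\Pi_0$ we have two bounds, with $N_0$ independent of $\tau$:
$$M\le N_0\log\tau,\qquad M\le-T\xi+2r\tau+N_0\log\tau.\tag{3.5}$$
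The first follows from (3.1), because the two exponential weights cancel under the integral defining $\mathcal B_z$. The second follows from (3.1) and (3.2).

Put
$$C_2=\max(2r,4C_1),\qquad E_i=(N_0+1)\log\tau+C_2\tau2^{-i\nu},\qquad t_0=T,\qquad t_{i+1}=t_i-2E_i/R_i .$$
We claim that
$$M\le-t_i\xi+E_i\quad\text{on }\Pi_i,\qquad0\le i\le I.\tag{3.6}$$

For $i=0$ this follows from (3.5). Assume it for some $i<I$, and take $U$ from Lemma 3. The subharmonic function $U+t_i\xi$ is at most $E_i+C_1b_i$ on $\Pi_i$. By (3.5), its upper limit on the diameter $\xi=0$ is at most $N_0\log\tau+C_1b_i$. This last number is at most $E_{i+1}$ when $\tau$ is large.

The harmonic measure of the circular arc of $\partial\Pi_i$ is
$$\frac2\pi\arctan\frac{2R_i\xi}{R_i^2-|z-\omega|^2},$$
which is at most $2\xi/R_i$ on $\Pi_{i+1}$. The maximum principle gives $M+t_i\xi\le E_{i+1}+2E_i\xi/R_i$ on $\Pi_{i+1}$. This proves (3.6).

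Summing the losses,
$$T-t_I\le\frac{2(N_0+1)\log\tau}{R_I}+\frac{2C_2\tau}{R_0}\sum_{i<I}2^{i(1-\nu)} .$$
If $\nu=2$, the last term is at most $T_0:=8C_2/\sqrt{\epsilon_0}$. If $1\le\nu<2$, it is $O(\tau^{1-2/\nu}\log\tau)=o(1)$, and we put $T_0=0$.

Finally, $\xi\le R_I$ at $z_*$, and $\tau2^{-I\nu}=(2R_I)^\nu/(\epsilon_0\tau)\le16/\epsilon_0$. Thus (3.6) gives
$$M(z_*)\le-(T-T_0-o(1))(z_*-\omega)+3(N_0+1)\log\tau+C,$$
uniformly in $\tau\ge z_*^2$ and $\eta$. This is (3.3). ∎

## 4. Boundary determination

From now on we assume the hypotheses of Theorem 1.

**Lemma 4.** *The differences of the densities, of the instantaneous moduli and, for a.e. $t<T$, of the kernels vanish to infinite order on $\partial\Omega$.*

*Proof.* We treat (E) first, with $z$ real and large. Let $(y,x_n)$ be boundary normal coordinates and $\mathbf n$ the inner normal. On $\partial\Omega$ write $\nabla y_1=\kappa(y)\mathbf t(y)$, with $\kappa>0$ and $|\mathbf t|=1$.

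A *profile* is $e^{-\kappa s}$ times a polynomial in $s$ whose coefficients are tame functions of $y$, supported in a fixed compact subset of the chart. Put
$$\nabla_0=i\kappa\mathbf t+\mathbf n\partial_s,\qquad\Delta_0=\partial_s^2-\kappa^2 .$$
On functions $e^{i\tau y_1}v(y,\tau x_n)$, Taylor expansion in $x_n=s/\tau$ gives $L\sim\tau^2L^0+\tau L^1+\cdots$. Each $L^k$ preserves profiles, and
$$L^0v=\mu\Delta_0v+(\lambda+\mu)\nabla_0(\nabla_0\cdot v),$$
with coefficients evaluated on the boundary.

The operator $\Delta_0$ maps profiles onto profiles. So does $L^0$, because
$$L^0\big[(\lambda+2\mu)\Delta_0v-(\lambda+\mu)\nabla_0(\nabla_0\cdot v)\big]=\mu(\lambda+2\mu)\Delta_0^2v .$$
Hence each profile $v_j\in\ker L_j^0$ is the leading term of a formal solution in powers of $1/\tau$.

Truncate this series at high order, cut off in $x_n$, and remove the error by solving a Dirichlet problem. We obtain exact solutions $u_j$ with $\|u_j\|_{H^1}\lesssim\tau$. Since the coefficients are real, $\bar u_2$ is also a solution. For any prescribed $J$ and all $\tau\ge1$,
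$$H_z(u_1,\bar u_2)=\sum_{k<J}I_k(z)\tau^{1-k}+\mathcal O(\tau^{1-J}),$$
where the $I_k$ do not depend on $J$.

By (2.1) and (2.2), the left side is $\mathcal O(\tau^2e^{-Tz})$. Evaluate at $\tau=\tau_0,2\tau_0,\dots,J\tau_0$ with $\tau_0=e^{Tz/(J+1)}$, and invert a Vandermonde matrix. This gives $|I_k|\lesssim\tau_0^{k-J}$. Since $J$ is arbitrary, $|I_k|\lesssim e^{-Tz}$.

Let $\dot\mu_{(k)}$ denote the $k$th normal derivative on $\partial\Omega$, and similarly for $\dot\lambda$ and $\dot\rho$. Assume the lemma is known for normal derivatives of $\dot\lambda,\dot\mu$ of order $<k$, and of $\dot\rho$ of order $<k-2$. Those derivatives are then $O(e^{-Tz})$. So, up to $\mathcal O(e^{-Tz})$, the number $I_k$ equals
$$\int_{\partial\Omega}\int_0^\infty\frac{s^k}{k!}\Big[\dot\lambda_{(k)}(\nabla_0\!\cdot v_1)\overline{(\nabla_0\!\cdot v_2)}+2\dot\mu_{(k)}\,\varepsilon_0(v_1):\overline{\varepsilon_0(v_2)}\Big]+\frac{z^\nu s^{k-2}}{(k-2)!}\dot\rho_{(k-2)}\,v_1\cdot\bar v_2\ ds\,dS .$$
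Here $\varepsilon_0$ is formed with $\nabla_0$, and the last term is absent if $k<2$.

Put $\vartheta=i\mathbf t-\mathbf n$. Direct substitution shows that $L^0$ annihilates
$$e^{-\kappa s}\,\mathbf t\times\mathbf n,\qquad e^{-\kappa s}\vartheta,\qquad e^{-\kappa s}\Big(p\,s\,\vartheta-\frac{1+p}\kappa\mathbf n\Big),\quad p=\frac{\lambda+\mu}{2\mu}.$$
Their divergences $\nabla_0\cdot v$ are $0$, $0$ and $e^{-\kappa s}$.

Use the same one of these three types for both media. Multiply $v_1$ by a test function $\psi(y)$, and $v_2$ by a cutoff equal to $1$ on $\operatorname{supp}\psi$. Put
$$X=\int\psi\,\kappa^2(2\kappa)^{-k-1}\dot\mu_{(k)}\,dS,\qquad Y=z^\nu\int\psi\,(2\kappa)^{1-k}\dot\rho_{(k-2)}\,dS .$$
The first two types show that $2X+Y$ and $8X+2Y$ are $\mathcal O(e^{-Tz})$. Hence so are $X$ and $Y$. Since $\psi$ is arbitrary, Lemma 1(2) gives the claim for $\dot\mu_{(k)}$ and $\dot\rho_{(k-2)}$. The third type then gives it for $\dot\lambda_{(k)}$. This completes the induction.

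In case (S), $L^0=\gamma\Delta_0$ and the single profile $e^{-\kappa s}$ suffices. ∎

**Extension.** Choose $B$ with $\overline\Omega\subset\frac12B$. Fix a linear extension operator that is bounded on every $C^l$ and produces functions supported in $\frac12B$. Use it to extend to $\mathbb R^n$ the kernels of medium 1 and the logarithms of $\rho_1$, $\mu_1^\circ$, $\lambda_1^\circ+\mu_1^\circ$ (or of $\gamma_1^\circ$).

Extend medium 2 by extending the differences. Extend by zero those covered by Lemma 4, and use the extension operator for the kernel differences at $t>T$. Then
$$\text{the differences of the coefficients are supported in }\tfrac12B\text{ and are }O(e^{-Tz})\text{ outside }\Omega.\tag{4.1}$$

## 5. Reduction to Laplace type

In both cases we construct differential operators $\mathcal P,E,\mathcal S$ such that
$$\mathcal PE=\mathcal SL\tag{5.1}$$
and $P=\mathcal P^t$ is admissible. Since $L^t=L$, transposing (5.1) shows that **$PW=0$ implies $Lu=0$ for $u=\mathcal S^tW$.**

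**Case (S).** With $g=\gamma^{1/2}$, take $E=g$, $\mathcal S=g^{-1}$ and
$$\mathcal P=\Delta-q,\qquad q=\Delta g/g+z^\nu/g^2 .$$

**Case (E).** Put
$$m=\tfrac12\log\mu,\quad c=\frac\mu{\lambda+\mu},\quad\beta=1+c,\quad\varrho=\frac\rho\mu,\quad\ell=(1-2c)\nabla m,\quad\nabla_\pm=\nabla\pm\ell,$$
$$Z=2\nabla^2m+4(1-c)\nabla m\otimes\nabla m+(\Delta m+|\nabla m|^2)I .$$
Define $Eu=(v,p)$ by $v=\mu^{1/2}u$ and $cp=\nabla_-\cdot v$. In the identity
$$\operatorname{div}\sigma(u)=\sum_k\partial_k(\mu\partial_ku)+\nabla\big[(\lambda+\mu)\operatorname{div}u+u\cdot\nabla\mu\big]-(\operatorname{div}u)\nabla\mu-(\nabla^2\mu)u,$$
the bracket equals $\mu^{1/2}p$, and $\mu^{1/2}\operatorname{div}u=c(p-2v\cdot\nabla m)$. Therefore
$$\mu^{-1/2}Lu=\Delta v+\nabla_+p-Zv-z^\nu\varrho v.\tag{5.2}$$
Applying $\beta^{-1}\nabla_-\cdot$ to the right side gives
$$\beta^{-1}\Big[\Delta(cp)+\nabla_-\!\cdot\nabla_+p+2\sum_k\partial_k\ell\cdot\partial_kv+\Delta\ell\cdot v-\nabla_-\!\cdot(Zv)-z^\nu(\varrho cp+\nabla\varrho\cdot v)\Big].\tag{5.3}$$

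For arbitrary $(v,p)$, let $\mathcal P(v,p)$ consist of the right side of (5.2) together with (5.3). Let
$$\mathcal Sf=\big(\mu^{-1/2}f,\ \beta^{-1}\nabla_-\cdot(\mu^{-1/2}f)\big).$$
Then (5.1) holds. The principal part of $\mathcal P$ is $\Delta$. Its $z^\nu$ term is block lower triangular with scalar diagonal blocks. So $P=\mathcal P^t$ is admissible.

The first-order part of $\mathcal P$ is $\mathcal N(\nabla)$, where
$$\mathcal N(\theta)(v,p)=\big(\theta p,\ \beta^{-1}[2(\theta\cdot\nabla\beta)p+\theta\cdot Qv]\big),\qquad Q_{ki}=2\partial_k\ell_i-Z_{ki}.\tag{5.4}$$

Write $W=(w,\beta g)$. The last component of $PW=0$ reads $\nabla_-\cdot(w-\nabla_+g)=c(\Delta g-z^\nu\varrho g)$. Hence, for $u=\mathcal S^tW$,
$$Eu=\big(w-\nabla_+g,\ \Delta g-z^\nu\varrho g\big).\tag{5.5}$$

**The basic estimate.** In both cases, apply Theorem 2 to $\mathcal B_z(W_1,W_2)=H_z(u_1,u_2)$, where $u_j=\mathcal S_j^tW_j$. Hypothesis (3.2) follows from (2.1) and (2.2).

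The coefficients of $P_j$ involve at most three derivatives of the symbols. For $\omega$ large, $K$ is therefore controlled by the densities and instantaneous moduli alone. So $T_0$ has the dependence stated in Theorem 1. Put $T_1=T-T_0>0$.

By (4.1) and (3.1), estimate (3.3) remains true, with some $N\ge4$, when the integral in (2.2) is extended to $B$. The extended integral is
$$H_z^B(u_1,u_2)=\int_B(L_2-L_1)u_1\cdot u_2=\int_B\mathcal S_2L_2u_1\cdot W_2=\int_B\mathcal P_2E_2u_1\cdot W_2 .$$
Since $(E_2-E_1)u_1$ has compact support and $\mathcal P_2^tW_2=0$, we may replace $E_2$ by $E_1$. Using $\mathcal P_1E_1u_1=0$, we conclude that
$$\begin{gathered}H_z^B(u_1,u_2)=\int_BE_1u_1\cdot(P_2-P_1)W_2,\\ |H_z^B(u_1,u_2)|\lesssim\tau^Ne^{-T_1z}\|e^{-\tau\eta\cdot x}W_1\|\,\|e^{\tau\eta\cdot x}W_2\| .\end{gathered}\tag{5.6}$$

**CGO solutions.** From now on $z$ is real and large, and $\tau\ge z^2$. Let $\theta=e_1+ie_2$ with $e_1,e_2$ orthonormal, and put $D=\theta\cdot\nabla$ and $\eta=e_1$. Then
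$$e^{-\tau\theta\cdot x}Pe^{\tau\theta\cdot x}=\tau\mathcal T+P,\qquad\mathcal T=2D+\sum_l\theta_lA_l .$$
Suppose $\mathcal TW^0=0$ and $\mathcal TW^k=-PW^{k-1}$ for $1\le k\le J$. Lemma 2 with $b=1$, followed by the interior estimate, gives an exact solution on any fixed ball:
$$W=e^{\tau\theta\cdot x}\Big(\sum_{k\le J}\tau^{-k}W^k+R\Big),\qquad\sum_{l\le2}\tau^{-l}\|\nabla^lR\|_{L^2}\lesssim\tau^{-J-1}\|W^J\|_{H^2}.\tag{5.7}$$
The last norm is taken on a slightly larger ball. The same holds with $-\theta$ in place of $\theta$.

**The bootstrap.** Let $a$ be the largest number in $[0,T_1]$ such that $\dot\gamma$, or all of $\dot\lambda,\dot\mu,\dot\rho$, belong to $\mathcal I_a$. The coefficients of $P_1-P_2$ then lie in $\mathcal I_a$.

If $a=T_1$, Lemma 1(2) proves Theorem 1. So assume $a<T_1$, and put $\delta=(T_1-a)/(N+1)$. For $\tau=e^{\delta z}$ we have
$$\tau^Ne^{-T_1z}=\tau^{-1}e^{-az}=e^{-(a+\delta)z}.\tag{5.8}$$
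We will show that the differences lie in $\mathcal I_{a+\delta/5}$, which contradicts the choice of $a$. Write $f\approx f'$ when $f-f'\in\mathcal I_{a+\delta}$.

## 6. The scalar equation

Given $\xi\in\mathbb R^n$, choose $e_1,e_2\perp\xi$. Use (5.7) with $J=0$, with phases $\pm\tau\theta$, and with amplitudes $e^{-i\xi\cdot x}$ and $1$. By (5.6) and (5.8),
$$\Big|\int\dot q\,e^{-i\xi\cdot x}\,dx\Big|\lesssim(1+|\xi|)^2\big(\tau^Ne^{-T_1z}+\tau^{-1}e^{-az}\big)=2(1+|\xi|)^2e^{-(a+\delta)z}.$$
Lemma 1(1) gives $\dot q\approx0$.

Subtracting the equations $\Delta g_j=q_jg_j-z^\nu/g_j$ yields
$$-\Delta\dot g+\Big(q_1+\frac{z^\nu}{g_1g_2}\Big)\dot g=-g_2\dot q .$$
For large $z$ the coefficient in parentheses is at least $1$, and $\dot g$ has compact support. Hence $\|\dot g\|\le\|g_2\dot q\|$, so $\dot\gamma\approx0$. This proves Theorem 1 in case (S). ∎

## 7. The viscoelastic system

Put $e_3=e_1\times e_2$, $\zeta=\theta\cdot x$ and $s=e_3\cdot x$. Then $D=2\partial_{\bar\zeta}$. Let $D^{-1}$ denote convolution with $1/(2\pi\zeta)$ in each plane $s=\text{const}$. In Steps 1–4 below, tameness and $\approx$ include derivatives in $\theta$.

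**Lemma 5.** *Let $A(z,x,\theta)$ be a square matrix, smooth in $(x,\theta)$ and convergent in $C^\infty_{\rm loc}$ as $z\to+\infty$. Fix a ball.*

1. *For $\theta$ near any given value, there is an invertible solution of $D\Phi+A\Phi=0$ on the ball, with $\Phi$ and $\Phi^{-1}$ tame. Consequently $DW+AW=F$ is solved on a slightly smaller ball by $W=\Phi D^{-1}(\chi\Phi^{-1}F)$, where $\chi$ is a cutoff.*
2. *If $X$ is tame and supported in the ball, and $DX+AX\approx0$, then $X\approx0$.*

*Proof.* (1) First take the limit matrix, and fix $\theta$ and $s$. The operator $D+A$ defines a holomorphic vector bundle on a large disc. This bundle is trivial [F, Theorem 30.4], so an invertible solution $\Phi$ exists.

If $A'$ is uniformly close to $A$, a Neumann series solves
$$\Xi=-D^{-1}\big[\chi\,\Phi^{-1}(A'-A)\Phi(I+\Xi)\big].$$
Then $\Phi(I+\Xi)$ is an invertible solution for $A'$ where $\chi=1$. Differentiating this equation bounds all derivatives of $\Xi$, including those in parameters.

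This gives smooth solutions on short $s$-intervals. On an overlap, two of them differ by an invertible right factor $h(\zeta,s)$ that is holomorphic in $\zeta$. Multiply one of them by $h(\zeta,\varsigma(s))$, where $\varsigma$ is a smooth map into the overlap that is the identity on a subinterval. The two solutions then agree on that subinterval and can be glued. Finitely many steps cover the required $s$-interval. One more perturbation handles nearby $\theta$ and large $z$.

(2) For compactly supported $X$, integration by parts gives
$$2k\|e^{k|\zeta|^2}X\|_{L^2}^2\le\|e^{k|\zeta|^2}\partial_{\bar\zeta}X\|_{L^2}^2 .$$
Since $A$ is bounded uniformly in $z$, a fixed large $k$ yields $\|X\|_{L^2}\le C\|DX+AX\|_{L^2}$. Now apply Lemma 1(1). ∎

Write $\mathcal N_j=\mathcal N_j(\theta)$ and
$$\mathcal E_\theta=\{(v,p)\in\mathbb C^4:\theta\cdot v=0\}.$$
This space has the basis $(\theta,0),(0,1),(e_3,0)$. By (5.4), $\mathcal N_j$ takes values in $\mathcal E_\theta$, and it converges as $z\to\infty$.

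For either sign of the phase, the equation $\mathcal TW=0$ reads $2DW=\mathcal N^tW$. For $W=(w,\beta g)$ this is
$$2Dw=g\,Q^t\theta,\qquad2\beta Dg=\theta\cdot w.\tag{7.1}$$

### Step 1. Three solutions for medium 1

We work on $6B$, locally in $\theta$, with $\tau=e^{\delta z}$ in the final estimates.

By (7.1), the pair $(g,\psi)$ with $\psi=\theta\cdot w$ satisfies the closed system
$$2\beta Dg=\psi,\qquad2D\psi=(\theta\cdot Q\theta)g .$$
Take a fundamental system $(g_i,\psi_i)$, $i=1,2$, from Lemma 5. Solve $2D\tilde w_i=g_iQ^t\theta$ and put $w_i=\tilde w_i+(\psi_i-\theta\cdot\tilde w_i)e_1$. Then $(w_i,g_i)$ solves (7.1). A third solution is $w=e_3$, $g=0$.

Apply (5.7) with $J=2$ to these three leading amplitudes, and divide the first two resulting solutions by $\tau$. By (5.5),
$$E_1u_1=e^{\tau\theta\cdot x}\big(a_i+\mathcal O_{L^2}(\tau^{-1})\big),\qquad\|e^{-\tau\theta\cdot x}W_1\|\lesssim1,\tag{7.2}$$
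where
$$a_i=(-\theta g_i,\,2Dg_i)\quad(i=1,2),\qquad a_3=(e_3-\theta g^1,\,2Dg^1).$$
Here $\beta g^1$ is the last component of the first correction $W^1$ of the third solution.

The matrix $\Phi_1=(a_1,a_2,a_3):\mathbb C^3\to\mathcal E_\theta$ is block triangular in the basis above. Its determinant is $\pm\beta^{-1}(g_1\psi_2-g_2\psi_1)$. So $\Phi_1$ and $\Phi_1^{-1}$ are tame.

Insert (7.2) into $\mathcal P_1E_1u_1=0$ and let $\tau\to\infty$ at fixed $z$. This gives
$$2D\Phi_1+\mathcal N_1\Phi_1=0 .$$

### Step 2. An approximate intertwiner

Let $\Phi_2$ be an invertible $4\times4$ solution of $2D\Phi_2+\mathcal N_2\Phi_2=0$ from Lemma 5. If $Dh=0$ on $2B$, each column of $h(\Phi_2^{-1})^t$ is a leading amplitude for $P_2$. Use it in (5.7) with $J=0$ and phase $-\tau\theta$, and insert the result and (7.2) into (5.6).

The leading term is $-\tau$ times an entry of $\int hF\,dx$, where
$$F=\Phi_2^{-1}(\mathcal N_1-\mathcal N_2)\Phi_1 .$$
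The operator $P_2-P_1$ has order one and coefficients in $\mathcal I_a$. So all other terms are $\mathcal O(e^{-az}\|h\|_{H^2(2B)})$. By (5.8),
$$\Big|\int hF\,dx\Big|\lesssim e^{-(a+\delta)z}\|h\|_{H^2(2B)} .$$

Take $h=\varphi(s)/(\zeta_0-\zeta)$ with $3r\le|\zeta_0|\le4r$. It follows that the tame function $Y=\frac12D^{-1}F$ satisfies $\|Y(\zeta_0,\cdot)\|_{H^{-2}(\mathbb R)}\lesssim e^{-(a+\delta)z}$, uniformly in such $\zeta_0$. By interpolation, $Y\approx0$ on $3r\le|\zeta|\le4r$.

Let $\chi(\zeta)$ be a cutoff equal to $1$ for $|\zeta|\le3r$ and to $0$ for $|\zeta|\ge4r$. Then $X=\chi\,\Phi_2Y\Phi_1^{-1}:\mathcal E_\theta\to\mathbb C^4$ is tame and supported in $5B$, and
$$2DX+\mathcal N_2X-X\mathcal N_1\approx\mathcal N_1-\mathcal N_2\quad\text{on }\mathcal E_\theta.\tag{7.3}$$

The conic $\mathcal C=\{[\theta]\in\mathbb{CP}^2:\theta\cdot\theta=0\}$ is a Riemann sphere, and the spaces $\mathcal E_\theta$ form a holomorphic bundle over it. Equation (7.3) is unchanged when $\theta$ is rescaled, is affine in $X$, and contains no derivative in $\theta$. A partition of unity on $\mathcal C$ therefore produces a tame solution $X(z,x,[\theta])$ defined on all of $\mathcal C$ and supported in $5B$.

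### Step 3. The intertwiner is negligible

Choose locally a holomorphic coordinate on $\mathcal C$, a holomorphic representative $\theta$, and a holomorphic frame of $\mathcal E$. The coefficients and the right side of (7.3) are then holomorphic in that coordinate.

Let $\bar\partial$ be the antiholomorphic derivative on $\mathcal C$. Then $\bar\partial X$ satisfies (7.3) with right side $0$. Lemma 5(2) gives $\bar\partial X\approx0$.

Write $X=(X^v,X^p)$, with values in $\mathbb C^3\times\mathbb C$. By (5.4), the first three rows of (7.3) are
$$2DX^v+\theta X^p-X^v\mathcal N_1\approx0.\tag{7.4}$$
Take the cross product with $\theta$. The middle term disappears, and Lemma 5(2) gives $\theta\times X^v\approx0$. Hence
$$X^v\approx\theta y,\qquad y=\bar\theta\cdot X^v/|\theta|^2 .$$
The functional $y$ on $\mathcal E_\theta$ is homogeneous of degree $-1$ in $\theta$, and $\bar\partial y\approx0$.

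For a function $f$ on $\mathcal C$, the Poincaré inequality and $\|\partial f\|_{L^2}=\|\bar\partial f\|_{L^2}$ show that $f$ differs from its mean by at most $C\|\bar\partial f\|_{L^2}$ in $L^2$. Apply this to the functions $y(\theta\times e,0)$, with $e\in\mathbb C^3$ fixed, and to $\theta\,y(0,1)$. All of them have degree zero in $\theta$. We obtain vectors $k(z,x)$ and $k'(z,x)$, independent of $\theta$, with
$$y(\theta\times e,0)\approx k\cdot e,\qquad\theta\,y(0,1)\approx k' .$$

The first relation is linear in $e$, so we may put $e=\theta$ and get $k\cdot\theta\approx0$. The second gives $k'\times\theta\approx0$. Null vectors span $\mathbb C^3$, so $k\approx0$ and $k'\approx0$.

The vectors $(\theta\times e,0)$ and $(0,1)$ span $\mathcal E_\theta$. Thus $y\approx0$ and $X^v\approx0$. By (7.4), $X^p\approx0$ as well. Now (7.3) gives
$$\mathcal N_1\approx\mathcal N_2\quad\text{on }\mathcal E_\theta.\tag{7.5}$$

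### Step 4. The Lamé moduli

Apply (7.5) to $(0,1)$. By (5.4), $D\log(\beta_1/\beta_2)\approx0$. Lemma 5(2) gives $\beta_1\approx\beta_2$, that is, $c_1\approx c_2$.

Next apply (7.5) to $(\theta,0)$. From the definitions of $Q$, $\ell$ and $Z$,
$$\theta\cdot Q\theta=-4\big[D(c\,Dm)+(1-c)(Dm)^2\big].$$
So the compactly supported function $f=D(m_1-m_2)$ satisfies
$$c_1Df+\big[Dc_1+(1-c_1)D(m_1+m_2)\big]f\approx0 .$$
Since $c_1$ is bounded away from zero, two applications of Lemma 5(2) give $f\approx0$ and then $m_1\approx m_2$. Therefore $\dot\mu\approx0$ and $\dot\lambda\approx0$.

### Step 5. The density

Given $\xi\in\mathbb R^3$, choose the frame with $e_3$ parallel to $\xi$. In (5.7) take $J=2$ and phases $\pm\tau\theta$. Use the leading amplitudes $(e^{-i\xi\cdot x}e_3,0)$ for medium 1 and $(e_3,0)$ for medium 2. Both solve (7.1).

By (5.5), the leading amplitudes of $\mu_1^{1/2}u_1$ and $\mu_2^{1/2}u_2$ are $e^{-i\xi\cdot x}e_3$ and $e_3$, up to multiples of $\theta$. Since $\theta\cdot\theta=\theta\cdot e_3=0$, their product is $e^{-i\xi\cdot x}$.

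All bounds are polynomial in $|\xi|$ and, by compactness, uniform in the frame. By Step 4 and (3.1), the stress term in $H_z^B$ is $\mathcal O(\tau^4e^{-(a+\delta)z})$ times such a polynomial. Thus (5.6) gives, for some $N'$,
$$\Big|\int\frac{\dot\rho}{\sqrt{\mu_1\mu_2}}\,e^{-i\xi\cdot x}\,dx\Big|\lesssim(1+|\xi|)^{N'}\Big(\tau^Ne^{-T_1z}+\tau^4e^{-(a+\delta)z}+\tau^{-1}e^{-az}\Big).$$
Take $\tau=e^{\delta z/5}$. By Lemma 1(1), $\dot\rho\in\mathcal I_{a+\delta/5}$.

All three differences now lie in $\mathcal I_{a+\delta/5}$, which contradicts the choice of $a$. Hence $a=T-T_0$, and Lemma 1(2) proves Theorem 1 in case (E). ∎

## References

[Be] B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, *Ann. of Math.* 169 (2009).

[BDU] A. L. Bukhgeim, G. V. Dyatlov, G. Uhlmann, Reconstruction of the memory from partial boundary measurements, *Contemp. Math.* 307 (2002).

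[CHS] G. Covi, M. V. de Hoop, M. Salo, Propagation of singularities and inverse problems for the viscoacoustic wave equation, arXiv:2603.24497.

[DD] H. Diao, U. Durdiev, Unique determination of the Lamé parameters in three dimensions, arXiv:2610.14741.

[DDDZ] H. Diao, Y. Dong, U. Durdiev, W. Zhou, Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity, arXiv:2611.07642.

[Dy] G. V. Dyatlov, Determination of the memory kernel from boundary measurements on a finite time interval, *J. Inverse Ill-Posed Probl.* 11 (2003).

[E] G. Eskin, Global uniqueness in the inverse scattering problem for the Schrödinger operator with external Yang–Mills potentials, *Comm. Math. Phys.* 222 (2001).

[ER] G. Eskin, J. Ralston, On the inverse boundary value problem for linear isotropic elasticity, *Inverse Problems* 18 (2002).

[F] O. Forster, *Lectures on Riemann Surfaces*, Springer, 1981.

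[GS] H. Grebnev, P. Stefanov, High-frequency wave propagation for the viscoelastic wave equation with singular memory, arXiv:2608.30138.

[J] J. Janno, Recovering a time- and space-dependent kernel in a hyperbolic integro-differential equation from a restricted Dirichlet-to-Neumann operator, *Electron. J. Differential Equations* 2004, no. 67.

[KSU] C. Kenig, J. Sjöstrand, G. Uhlmann, The Calderón problem with partial data, *Ann. of Math.* 165 (2007).

[NU] G. Nakamura, G. Uhlmann, Inverse problems at the boundary for an elastic medium, *SIAM J. Math. Anal.* 26 (1995).

[O] OpenAI, preprint on global uniqueness in smooth isotropic elasticity, October 2026; discussed in [DD].

[QFYZ] D. Qiu, S.-R. Fu, Y. Ye, T. Zhou, Simultaneous recovery of elastic and viscous coefficients in a Kelvin–Voigt equation, arXiv:2611.18242.

[R] V. G. Romanov, On the determination of the coefficients in the viscoelasticity equations, *Siberian Math. J.* 55 (2014).

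[Si] B. Simon, A new approach to inverse spectral theory, I, *Ann. of Math.* 150 (1999).

[SU] J. Sylvester, G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, *Ann. of Math.* 125 (1987).
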